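\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\SBV}{SBV}
\DeclareMathOperator{\GSBV}{GSBV}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}
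\numberwithin{equation}{section}

\title{Vectorial free discontinuity problems and spiralling crack tips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for maps from the plane to the plane, the regularity predicted by the Mumford--Shah conjecture is destroyed by arbitrarily small perturbations of the Dirichlet integral within the class of uniformly convex, homogeneous energies. We first exhibit explicit norms on $2\times2$ matrices, arbitrarily close to the Euclidean one, for which a map jumping on a logarithmic spiral is a global minimiser. The proof rests on the Sobolev approximation of functions with small jump set. Secondly, we show that for an open set of energies no minimiser has a crack tip of class $C^1$.
\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^2$ be an open set and let $f:\R^{2\times2}\to[0,+\infty)$ be uniformly convex and positively homogeneous of degree two. This paper concerns the shape of the jump set $J_u$ of minimisers of
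\begin{equation}\label{eq:F}
 F(u,A):=\int_A f(\nabla u)\dd x+\H^1(J_u\cap A),\qquad u\in\GSBV^2_{\rm loc}(\Omega,\R^2).
\end{equation}
We call $u$ a \emph{local minimiser} if $F(u,A)\le F(v,A)$ whenever $A$ is open and $\{u\ne v\}\Subset A\Subset\Omega$, and a \emph{global minimiser} if, in addition, $\Omega=\R^2$. For $f(\xi)=|\xi|^2$ we recover the Mumford--Shah functional, which we denote by $\MS$ for both scalar and vector-valued functions.

We say that $J_u$ is a \emph{$C^1$ network} if, up to an $\H^1$-null set, it is a locally finite union of compact, embedded $C^1$ arcs that meet only at their endpoints. A point $x_0\in\Omega$ is a \emph{regular tip} if, near $x_0$ and up to a null set, $J_u$ is a single such arc ending at $x_0$. Mumford and Shah \cite{MS} conjectured that the jump set of a scalar minimiser of $\MS$ is a $C^1$ network whose only singularities are regular tips and triple junctions. Proofs have appeared very recently \cite{De,OA}. It is natural to ask whether this structure is a consequence of ellipticity and scale invariance, and so extends to \eqref{eq:F}. We prove that it does not, not even for small perturbations of $\MS$.

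\paragraph{Main results}
Let $\mathscr H$ be the Banach space of positively $2$-homogeneous functions on $\R^{2\times2}$ that are of class $C^2$ away from the origin, with norm $\|h\|:=\sup_{\xi\ne0}|D^2h(\xi)|$. We write $\rot\xi:=\xi_{21}-\xi_{12}$ and set
\begin{equation}\label{eq:feps}
 f_\eps(\xi):=|\xi|^2+\eps h(\xi),\qquad
 h(\xi):=(\tr\xi)^2+8\,\frac{\tr\xi\,\rot\xi\,\det\xi}{|\xi|^2}.
\end{equation}
For small $\eps$, the function $f_\eps$ is uniformly convex and is the square of a norm. It satisfies $f_\eps(O\xi O^T)=f_\eps(\xi)$ for every rotation $O$. We identify $\R^2$ with $\C$.

\begin{mainthm}\label{thm:A}
For every sufficiently small $\eps>0$ there exist $\beta=\eps/\sqrt8+O(\eps^2)$ and a real-analytic function $P:[0,2\pi]\to\C$, with $P(0)\ne P(2\pi)$, such that the map $U$ defined by
\[
 U\big(e^{(1+i\beta)t+i\theta}\big):=e^{(\frac12+i\beta)t}P(\theta),\qquad t\in\R,\quad 0<\theta<2\pi,
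\]
is a global minimiser of \eqref{eq:F} with $f=f_\eps$. Its jump set is the logarithmic spiral $\{e^{(1+i\beta)t}:t\in\R\}$.
\end{mainthm}

Thus the crack winds infinitely many times around its tip. The blow-ups of $U$ at the origin form a circle of distinct maps, and none of them is homogeneous. Our second result shows that the loss of regularity does not depend on the symmetry of $f_\eps$ or on a special choice of data.

\begin{mainthm}\label{thm:B}
There exists $\eps_0>0$ such that the following holds whenever $0<\eps\le\eps_0$ and $f\in\mathscr H$ satisfies $\|f-f_\eps\|\le\eps^2$.
\begin{enumerate}[(i)]
\item No local minimiser of \eqref{eq:F}, in any open set, has a regular tip.
\item Let $(U_0,K_0)$ be the cracktip \eqref{eq:tip} and let $u_*$ satisfy $\|u_*-(U_0,0)\|_{H^1(B_2\setminus K_0)}\le\eps_0$. If $u$ minimises $F(\cdot,B_2)$ among the maps equal to $u_*$ outside $B_1$, then $J_u$ is not a $C^1$ network in $B_1$.
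\end{enumerate}
\end{mainthm}

The minimisers in (ii) exist by \cite{Fr}. Hence the analogue of the Mumford--Shah conjecture fails for an open set of boundary data and for an open set of densities whose closure contains $|\xi|^2$. Smooth densities, fidelity terms, higher dimensions and torus-valued maps are discussed in Remarks~\ref{rk:variants} and~\ref{rk:torus}. Our densities are not quadratic forms, and we make no claim about quadratic or scalar problems.

\paragraph{Background and motivations}
The regularity theory for free discontinuity problems starts from the essential closedness of the jump set, due to De~Giorgi, Carriero, and Leaci \cite{DGCL}. This property is very robust. It holds for anisotropic homogeneous densities \cite{FF}, for Griffith's energy \cite{CFI2}, and, as shown by Dipasquale and Stroffolini \cite{DS}, for sphere-valued maps and variable exponents. The proofs in \cite{CFI2,DS} rely on the Sobolev approximation of functions with small jump set introduced by Conti, Focardi, and Iurlano \cite{CFI1}; see also \cite{CCS}.

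The geometry of the closed crack is best understood for $\MS$, for which we refer to \cite{AFP,Da,DLF}. Tips have been a persistent difficulty. Bonnet \cite{Bo} classified the blow-ups of connected cracks, and Bonnet and David \cite{BD} proved that the cracktip is a global minimiser. These works left open whether a crack can spiral slowly around its end. This was excluded by Andersson and Mikayelyan \cite{AM} and by De~Lellis, Focardi, and Ghinassi \cite{DLFG}. The classification of blow-ups was then completed by Deangelis \cite{De}; see also \cite{OA}. On the vectorial side, a regularity theory for connected Griffith cracks has just been developed by Labourie, Lemenant, and Nahon \cite{LLN}. We know of no earlier example of a spiralling tip for a planar functional of the form \eqref{eq:F}. The phenomenon is caused by the crack: unlike in the polyconvex example of \cite{GT}, the bulk energy is uniformly convex.

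Proving that a configuration with a tip is minimising is delicate in itself. Calibrations are not available even for the cracktip \cite{CP}, and the second-variation criteria of \cite{CMM,BM} concern regular cracks. We obtain the minimality of the spiral from the results of Bonnet and David by a perturbation argument, which needs no regularity theory for the perturbed functional.

\paragraph{Proofs of the main results: a sketch}
For $\eps=0$, each map $e^{i\chi}U_0$ is a minimiser. For $\eps>0$, two effects appear at first order. The direction $\chi$ of the opening drifts with the logarithmic scale $t$ at speed $\frac\eps2\cos2\chi$. Moreover, the tip feels a sideways force of size $\frac\eps2\sin2\chi$, which can only be balanced if the crack turns at that rate. The first effect is computed with Bueckner's weight function \cite{Bu}, and the second with the vector form of Rice's $J$-integral \cite{Ri}. The two cannot vanish together, and this gives Theorem~\ref{thm:B}. When they are equal, the opening and the crack turn together and we find a critical spiral.

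To prove that the spiral is minimising, we first consider competitors whose crack is a Lipschitz graph over it. For these, an explicit stress field gives a coercive lower bound. Next, we consider an arbitrary competitor that is close to the spiral at all scales larger than $r$. We extract a Lipschitz graph from its jump set and remove the remaining jumps by Sobolev approximation. It follows that the competitor gains at most $Cr$. Finally, a blow-up at the smallest such scale, together with the rigidity of the cracktip, shows that $r$ can always be halved.

\paragraph{Organisation of the paper}
Section~\ref{sec:prel} contains the notation, the known results we use, and two elementary integrals. Theorem~\ref{thm:A} is proved in Section~\ref{sec:spiral} and Theorem~\ref{thm:B} in Section~\ref{sec:notip}. These two sections are independent of each other.

\section{Preliminaries}\label{sec:prel}

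\subsection{Notation}
\begin{enumerate}[(i)]
\item We write $a\cdot b$ and $\xi:\zeta$ for the Euclidean products of vectors and of matrices, and set $(a\otimes b)c:=(b\cdot c)a$. Thus $\xi e^{i\theta}$ is the matrix $\xi$ applied to the vector $(\cos\theta,\sin\theta)$.
\item $B_R$ is the open disc of radius $R$ centred at the origin, and $A_I:=\{x:|x|\in I\}$. We always write $r=|x|=e^t$.
\item With $k:=\sqrt{2/\pi}$, the \emph{cracktip} $U_0$ and its harmonic conjugate $V_0$ are given by
\begin{equation}\label{eq:tip}
 (U_0+iV_0)(re^{i\theta}):=k\sqrt r\,e^{i\theta/2}\quad(0<\theta<2\pi),\qquad K_0:=[0,+\infty)\times\{0\}.
\end{equation}
We have $\nabla U_0=\frac k2r^{-1/2}e^{i\theta/2}$.
\item We refer to \cite{AFP} for the spaces $\SBV$ and $\GSBV$, the chain rule, and slicing by lines and circles. The superscript $2$ means that $\MS$ is finite. We use \emph{Ambrosio's theorem} \cite[Theorems~4.7 and~4.8]{AFP} in the following form. A uniformly bounded sequence with bounded $\MS$ energy has a subsequence converging in $L^2$ to an $\SBV^2$ function. The gradients converge weakly, and both terms of $\MS$ are lower semicontinuous on open sets.
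\end{enumerate}

\subsection{The cracktip and the Sobolev approximation}

\begin{theorem}[Bonnet and David]\label{thm:BD}\leavevmode
\begin{enumerate}[(a)]
\item $U_0$ is a global minimiser of $\MS$ among scalar functions.
\item Let $\m$ be a Radon measure on $\R^2$ such that $R^{-1}\m(R\,\cdot)$ converges weakly$^*$ to $\MS(U_0,\cdot)$ as $R\to+\infty$. Suppose that for every $R$ there is a bounded scalar local minimiser $w_R$ of $\MS$ in $B_R$ with $\MS(w_R,\cdot)=\m$ in $B_R$. Then there is $y\in\R^2$ such that $w_R=\pm U_0(\cdot-y)+\mathrm{const}$ for $R>|y|$.
\end{enumerate}
\end{theorem}

Part (a) is the main result of \cite{BD}; see also \cite{DDF}. Part (b) is a form of their rigidity theorem. Indeed, by \cite{DGCL} and \cite[Theorem~2.2.3]{DLF}, a subsequence of $\{w_R\}$ converges to a generalised global minimiser with energy measure $\m$, and all its blow-downs have crack $K_0$. By $\eps$-regularity near lines \cite[Theorem~1.3.3]{DLF}, its crack is a single arc outside a compact set. It is therefore a cracktip \cite[Theorem~1.4.6]{DLF}, so $\m=\MS(U_0(\cdot-y),\cdot)$ for some $y$. Finally, a harmonic function with Neumann condition on a slit disc is determined by the modulus of its gradient, up to sign and constants.

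\begin{lemma}[Sobolev approximation]\label{lem:sob}
Let $\Pi:=(0,2)\times(0,2\pi)$. There are $c,C>0$ such that, for every bounded $z\in\SBV^2(\Pi,\R^2)$ with $\H^1(J_z)\le c$, there is $\tilde z\in H^1(\Pi,\R^2)$ with
\[
 |\{\tilde z\ne z\}|\le C\,\H^1(J_z)^2,\qquad \int_\Pi|\nabla\tilde z|^2\le C\int_\Pi|\nabla z|^2 .
\]
\end{lemma}

This is the unconstrained approximation of \cite[Section~3.1]{DS}, modelled on \cite[Proposition~3.2]{CFI1}, with constant exponent $2$. One applies it after extending $z$ by even reflections to a fixed large disc.

\subsection{Stress and energy-momentum tensor}
Let $f=|\xi|^2+\eps h$, where for the moment $h\in\mathscr H$ is arbitrary. With a map $u$ we associate
\[
 \sigma:=\tfrac12Df(\nabla u)=\nabla u+\tfrac\eps2Dh(\nabla u),\qquad T:=f(\nabla u)\,\mathrm{Id}-2\nabla u^T\sigma .
\]
By homogeneity, $f(\nabla u)=\sigma:\nabla u$. Denoting by $\xi_1,\xi_2$ the columns of $\xi$, we have
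\begin{equation}\label{eq:T}
 \tr T=0,\qquad T_{12}-T_{21}=\eps\,\omega(\nabla u),\qquad\text{where }\ \omega(\xi):=Dh(\xi):(\xi_2\,|-\xi_1).
\end{equation}
If $X$ is Lipschitz with compact support and $\tau$ is the unit tangent to $J_u$, the first variation of $F$ along $u\circ(\mathrm{id}+sX)^{-1}$ is
\begin{equation}\label{eq:inner}
 \int T:\nabla X\dd x+\int_{J_u}\tau\cdot\partial_\tau X\dd\H^1 .
\end{equation}
We call $v$ a \emph{conjugate} of $u$ if $\sigma\nu=\partial_{i\nu}v$ for every vector $\nu$. Where $u$ is smooth and has a conjugate, $\sigma$ and $T$ are divergence free. Moreover, along a positively oriented circle with outer normal $\nu$,
\begin{equation}\label{eq:flux}
 e\cdot T\nu\dd\H^1=-(\partial_eu\cdot\mathrm dv+\partial_ev\cdot\mathrm du)\qquad\text{for every }e\in\R^2 .
\end{equation}
Apart from its symmetry and analyticity, the function $h$ in \eqref{eq:feps} enters only through the next lemma.

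\begin{lemma}\label{lem:int}
Let $h$ be as in \eqref{eq:feps}, $q=e^{i\chi}$, and $\xi(\theta):=\frac k2\,q\otimes e^{i\theta/2}$. Then
\[
 \int_0^{2\pi}Dh(\xi(\theta))e^{3i\theta/2}\dd\theta=-2\pi k\cos(2\chi)\,iq,\qquad
 \int_0^{2\pi}\omega(\xi(\theta))\cos\theta\dd\theta=-\tfrac12\sin2\chi .
\]
\end{lemma}

\begin{proof}
At $\xi=q\otimes e^{is}$ we have $\tr\xi=\cos(\chi-s)$, $\rot\xi=\sin(\chi-s)$, $\det\xi=0$, and $\operatorname{cof}\xi=iq\otimes ie^{is}$. Therefore
\[
 Dh(\xi)e^{3is}=2\cos(\chi-s)e^{3is}+4\sin(2\chi-2s)\sin(2s)\,iq,
\]
and $\omega(\xi)=-\partial_sh(q\otimes e^{is})=-\sin(2\chi-2s)$. Put $s=\theta/2$, integrate, and use homogeneity.
\end{proof}

\section{A global minimiser with spiral jump set}\label{sec:spiral}

This section is devoted to Theorem~\ref{thm:A}, and $f=f_\eps$ throughout. We construct $U$ in Section~\ref{sec:crit}. We then compare it with larger and larger classes of competitors.

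\subsection{The critical spiral}\label{sec:crit}
Given $\beta$, we use the coordinates $x=e^{(1+i\beta)t+i\theta}$ and denote by $K$ the closure of the spiral $\{\theta=0\}$.

\begin{prop}\label{prop:crit}
For small $|\eps|$ there are $\beta=\eps/\sqrt8+O(\eps^2)$ and $P,Q:[0,2\pi]\to\C$, real-analytic in $(\theta,\eps)$, with the following properties. At $\eps=0$ we have $(P,Q)=kq(\cos\frac\theta2,\sin\frac\theta2)$, with $q=e^{i\pi/8}$. The map $V:=e^{(1/2+i\beta)t}Q(\theta)$ is a conjugate of $U:=e^{(1/2+i\beta)t}P(\theta)$ and vanishes on both sides of $K$. The first variation \eqref{eq:inner} at $U$ vanishes for every $X$.
\end{prop}

\begin{proof}\setcounter{step}{0}
We first leave the exponent free and look for $(U,V)=e^{(\frac12+\ell+i\beta)t}(P,Q)(\theta)$, with $\ell\in\R$ small.

\begin{step}[Reduction to an ordinary differential equation]
By the homogeneity and the symmetry of $f_\eps$, it suffices to impose conjugacy at $t=0$. There,
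\[
 \nabla U=\xi:=\big((\tfrac12+\ell+i\beta)P-\beta P'\big)\otimes e^{i\theta}+P'\otimes ie^{i\theta},
\]
and the conditions read
\begin{equation}\label{eq:ode}
\begin{aligned}
 Q'+\beta P'&=(\tfrac12+\ell+i\beta)P+\tfrac\eps2Dh(\xi)e^{i\theta},\\
 P'-\beta Q'&=-(\tfrac12+\ell+i\beta)Q-\tfrac\eps2Dh(\xi)\,ie^{i\theta}.
\end{aligned}
\end{equation}
We prescribe $P(0)=kq$, with $q=e^{i\chi}$, and $Q(0)=0$. For $\ell=\beta=\eps=0$ the solution is $kq(\cos\frac\theta2,\sin\frac\theta2)$, and $\xi\ne0$ along it. Near this solution, \eqref{eq:ode} can be solved for $(P',Q')$. We obtain a solution on $[0,2\pi]$ depending analytically on $(\ell,\beta,\eps,\chi)$. Let
\[
 \J(t):=\int_{\partial B_{e^t}}T\nu\dd\H^1=e^{(2\ell+i\beta)t}\J(0).
\]
For the unperturbed solution, \eqref{eq:flux} gives $\J=-1\in\C$. We shall solve the three real equations
\begin{equation}\label{eq:three}
 Q(2\pi)=0,\qquad \J(0)\cdot(i-\beta)=0 .
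\end{equation}
The last one says that $\J$ is tangent to $K$.
\end{step}

\begin{step}[First-order expansions]
Write $\approx$ for equality up to terms of second order in $(\ell,\beta,\eps)$. We claim that
\begin{equation}\label{eq:exp}
 Q(2\pi)\approx-2\pi kq\big(\ell+i\beta-\tfrac{i\eps}2\cos2\chi\big),\qquad
 \J(0)\cdot(i-\beta)\approx2\pi\ell-\beta+\tfrac\eps2\sin2\chi .
\end{equation}
With $c=\cos\frac\theta2$ and $s=\sin\frac\theta2$, system \eqref{eq:ode} gives
\[
 (Qc-Ps)'=(\ell+i\beta)(Pc+Qs)-\beta(P'c+Q's)+\tfrac\eps2Dh(\xi)e^{3i\theta/2}.
\]
At order zero, $Pc+Qs=kq$ and $P'c+Q's=0$. The first expansion follows by integration and Lemma~\ref{lem:int}.

For the second one, suppose first that $\eps=0$. The components of $U$ and $V$ along $iq$ are of first order, so their contribution to $\J$ is of second order. The function $p:=q\cdot P+i\,q\cdot Q$ satisfies $(1+i\beta)p'\approx i(\frac12+\ell)p$. Hence, near the unit circle, $q\cdot U+i\,q\cdot V\approx G(x):=kx^{(1+d)/2}$, with $d:=2\ell-i\beta$. By \eqref{eq:flux},
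\[
 \J(0)\cdot e\approx-\operatorname{Im}\Big(e\int_{\partial B_1}G'(x)^2\dd x\Big)\approx-\operatorname{Re}\big(e\,(1+2d+i\pi d)\big).
\]
For $e=i-\beta$, this is $2\pi\ell-\beta$ at first order.

Suppose now that $\ell=\beta=0$. Then $T$ is divergence free and homogeneous of degree $-1$, so the vector $T\,ie^{i\theta}$ is constant on the unit circle. This vector is vertical, because $\sigma\,ie^{i\theta}=0$ at $\theta=0$. From \eqref{eq:T} it follows that the vertical component of $Te^{i\theta}$ is $-\eps\,\omega(\xi)\cos\theta$. By Lemma~\ref{lem:int}, $\J(0)\cdot i\approx\frac\eps2\sin2\chi$. This proves \eqref{eq:exp}.
\end{step}

\begin{step}[Conclusion]
Put $\ell=\eps\ell_1$ and $\beta=\eps\beta_1$, and divide \eqref{eq:three} by $\eps$. We get an analytic system which, at $\eps=0$, is equivalent to
\[
 \ell_1=0,\qquad \beta_1=\tfrac12\cos2\chi,\qquad \beta_1=2\pi\ell_1+\tfrac12\sin2\chi .
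\]
The solution $(\ell_1,\beta_1,\chi)=(0,1/\sqrt8,\pi/8)$ is nondegenerate. The implicit function theorem thus yields a solution of \eqref{eq:three} for small $\eps$.

Since $V=0$ on both sides of $K$, we have $T\nu=f(\nabla U)\nu$ there, where $\nu$ is the normal to $K$. By the divergence theorem on slit annuli, $\J'(0)=(2\ell+i\beta)\J(0)$ is normal to $K$. As $\J(0)$ is tangent and nonzero, $\ell=0$. We multiply $P$ and $Q$ by $|\J(0)|^{-1/2}$ and obtain $\J=-\tau$ along $K$, with $\tau$ pointing away from the origin.

Finally, the rows of $T$ have stream functions in $\R^2\setminus K$. These are $O(|\log r|)$ at the origin, and their jump across $K$ is $\J$. Stokes' theorem gives $\int T:\nabla X\dd x=\int_K\J\cdot\partial_\tau X\dd\H^1$, so \eqref{eq:inner} vanishes.\qedhere
\end{step}
\end{proof}

For the rest of this section, $q:=e^{i\pi/8}$. A \emph{competitor} is a map $u$ of locally finite energy that equals $U$ outside a compact set. We put
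\[
 \E(u):=F(u,B_R)-F(U,B_R)\qquad(R\text{ large}).
\]
We must prove that $\E\ge0$. It suffices to consider locally bounded competitors, as we see by projecting $u$ onto a large ball of the target and using dominated convergence. The rescalings
\[
 S_Ru(x):=R^{-\frac12-i\beta}\,u(R^{1+i\beta}x)
\]
fix $U$ and satisfy $\E(S_Ru)=\E(u)/R$.

\subsection{Lipschitz graphs over the spiral}
Let $b(\theta):=1-\frac25\sin^2\frac\theta2$. For a compactly supported function $\psi:\R\to\R$ with small Lipschitz norm, let $\Phi_\psi$ be the bi-Lipschitz map of the plane given by $(t,\theta)\mapsto(t,\theta+\psi(t)b(\theta))$. We set
\[
 K_\psi:=\Phi_\psi(K),\qquad U_\psi:=U\circ\Phi_\psi^{-1},\qquad V_\psi:=V\circ\Phi_\psi^{-1},\qquad N(\psi):=\int_\R\psi'^2e^t\dd t .
\]
We define $\sigma_\psi$ by $\sigma_\psi\nu=\partial_{i\nu}V_\psi$, and put $\varrho_\psi:=\frac12Df(\nabla U_\psi)-\sigma_\psi$. Then $|\sigma_\psi|\le Cr^{-1/2}$. Since $V_\psi$ vanishes on $K_\psi$,
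\begin{equation}\label{eq:free}
 \int\sigma_\psi:\nabla\zeta\dd x=0\qquad\text{for all }\zeta\in H^1(\R^2\setminus K_\psi,\R^2)\text{ with bounded support.}
\end{equation}

\begin{lemma}\label{lem:second}
There are $\gamma_0,\eta\in(0,1)$ such that, if $\eps$ is small and $|\psi|+|\psi'|\le\gamma_0$, then
\[
 \E(U_\psi)-(1+\eta)\int|\varrho_\psi|^2\dd x\ge\frac1{40}N(\psi).
\]
\end{lemma}

\begin{proof}
Change variables by $\Phi_\psi$ and integrate in $\theta$. By the symmetry of $U$,
\[
 \E(U_\psi)=\int_\R G_1(\psi,\psi',\eps)e^t\dd t,\qquad \int|\varrho_\psi|^2\dd x=\int_\R G_2(\psi,\psi',\eps)e^t\dd t,
\]
where $G_1,G_2$ are smooth near the origin of $\R^3$. At $(\psi,\psi')=0$, the function $G_1$ vanishes and $G_2$ vanishes to second order. The part of $G_1$ that is linear in $(\psi,\psi')$ integrates to zero, by Proposition~\ref{prop:crit}. We also have Hardy's inequality $\int\psi^2e^t\dd t\le4N(\psi)$. It therefore suffices to show that, at $\eps=0$, the quadratic part of $G_1-G_2$ integrates to at least $N(\psi)/20$.

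At $\eps=0$ we have $|\nabla U_\psi|^2-|\varrho_\psi|^2=2\sigma_\psi:\nabla U_\psi-|\nabla V_\psi|^2$. The first term is a sum of Jacobian determinants, so its pull-back does not depend on $\psi$. With $Y:=\psi b$, the pull-back of $|\nabla V_\psi|^2\dd x$ is
\[
 \Big(|\partial_tV|^2(1+\partial_\theta Y)-2\,\partial_tY\,\partial_tV\cdot\partial_\theta V+|\partial_\theta V|^2\,\frac{1+(\partial_tY)^2}{1+\partial_\theta Y}\Big)\dd t\dd\theta .
\]
Here $|\partial_\theta V|^2=\frac1{2\pi}e^t\cos^2\frac\theta2$. The length element of $K_\psi$ is $e^t\sqrt{1+\psi'^2}\dd t$. Hence the quadratic part of $G_1-G_2$ is
\[
 \frac{\psi'^2}2-\frac1{2\pi}\int_0^{2\pi}\big(\psi'^2b^2+\psi^2b'^2\big)\cos^2\tfrac\theta2\dd\theta=\frac9{100}\psi'^2-\frac1{100}\psi^2,
\]
because $\int b^2\cos^2\frac\theta2=\frac{41}{50}\pi$ and $\int b'^2\cos^2\frac\theta2=\frac1{50}\pi$. Hardy's inequality concludes the proof.
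\end{proof}

\subsection{Competitors close to the spiral at all large scales}
Let $d(u,R)$ be the infimum of the numbers $\delta>0$ such that
\[
 \int_{B_R}|\nabla u-\nabla U|^2\le\delta R,\qquad \H^1(J_u\cap B_R)\le(1+\delta)R,\qquad \big|B_R\cap\{|u-U|>\delta\sqrt R\}\big|\le\delta R^2 .
\]
Note that $d(S_Ru,1)=d(u,R)$. The following estimate is the core of the proof.

\begin{prop}\label{prop:main}
There are $\delta_0,C>0$ such that the following holds for all small $\eps$. Let $u$ be a locally bounded competitor with $\E(u)\le0$. Suppose that, for some $a\in\R^2$, we have $d(u-a,R)\le\delta_0$ for all $R\ge1$. Then there is $\psi$ as in Lemma~\ref{lem:second} such that $z:=u-U_\psi$ satisfies
\begin{gather}
 |\E(u)|+N(\psi)+\int|\nabla z|^2\dd x+\H^1(J_u\setminus K_\psi)\le C,\label{eq:main}\\
 \big|B_R\cap\{|z-a|>R^{1/3}\}\big|\le CR^{3/2}\qquad\text{for all }R\ge1.\label{eq:main2}
\end{gather}
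\end{prop}

\begin{proof}\setcounter{step}{0}
We denote by $o(1)$ any quantity that tends to zero as $\delta_0,\eps\to0$, uniformly in $u$, $a$, and $R\ge1$. Accordingly, $o(R)$ means $o(1)R$.

\begin{step}[A measure that accounts for the holes in the crack]
The set
\[
 \mathcal C:=\big\{(e^{i\theta},kq\cos\tfrac\theta2):0\le\theta\le2\pi\big\}\subset\mathbb S^1\times\C
\]
is an embedded arc with distinct endpoints. Hence there are $c_0>0$ and a real function $\Theta\in C_c^\infty(\mathbb S^1\times\C)$ such that $\mathrm d\Theta=\mathrm d\theta/2\pi$ in the $3c_0$-neighbourhood of $\mathcal C$. Set
\[
 y:=e^{-(\frac12+i\beta)t}(u-a),\qquad W:=\Theta(e^{i\theta},y),\qquad g:=8\,\Big|\nabla W-\frac{\nabla\theta}{2\pi}\Big| .
\]
Then $W\in\SBV_{\rm loc}(\R^2\setminus\{0\})$ and $J_W\subset J_u$, up to a null set. Let $E$ be the set where $(e^{i\theta},y)$ lies outside that neighbourhood. The set $E$ is bounded, and by the chain rule
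\begin{equation}\label{eq:g}
 g\le C\big(r^{-1}+r^{-1/2}|\nabla u|\big)\mathbf 1_E .
\end{equation}
On $E$ we have $|u-a-U|\ge2c_0\sqrt r$, so $|E\cap B_R|=o(R^2)$. It follows that $\int_{E\cap B_R}r^{-1}=o(R)$ and, by the Cauchy--Schwarz inequality, that $\int_{B_R}g=o(R)$. We define
\[
 m:=\H^1\res J_u+g\dd x,\qquad \mu(I):=m(A_I)-|I|\quad\text{for bounded Borel }I\subset(0,+\infty).
\]

We discard the null set of radii at which the slicing theorem fails for $W$. Let $n(r):=\#(J_u\cap\partial B_r)$ and $G(r):=\int_{\partial B_r}g$. The jumps of $W$ along $\partial B_r$ add up to $-1$, with an error of at most $G(r)/8$. In particular, $G(r)\ge8$ if $n(r)=0$. Call $r$ \emph{regular} if $n(r)=1$ and $G(r)<1$. In this case let $p(r)$ be the point of $J_u\cap\partial B_r$; the jump of $W$ there has size at least $7/8$. We have $n+G\ge1$ at all radii, and $n+G\ge2$ at those that are not regular. By the coarea inequality, $\mu$ is a nonnegative measure with density at least $1$ at almost every non-regular radius. Moreover,
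\begin{equation}\label{eq:mu}
 \mu((0,R))=o(R).
\end{equation}

We claim that, for regular radii $r_1<r_2$,
\begin{equation}\label{eq:two}
 |p(r_2)-p(r_1)|\le m(A_{(r_1,r_2)}).
\end{equation}
Let $e$ be the direction of $p(r_2)-p(r_1)$, and let $p(r_1)\cdot e<s<p(r_2)\cdot e$. Consider the oriented boundary of $A_{(r_1,r_2)}\cap\{x\cdot e<s\}$. The integral of $\mathrm d\theta$ along it vanishes. So, for almost every $s$, the sum of the jumps of $W$ along it is at most $\frac18\int g$ in absolute value. The circular part of this boundary contains exactly one jump, at $p(r_1)$, and contributes less than $2$ to $\int g$. Hence the straight part either meets $J_u$ or contributes at least $5$ to $\int g$. Integrating in $s$ gives \eqref{eq:two}.
\end{step}

\begin{step}[Construction of the graph]
We use the customary maximal function argument. Fix a small absolute constant $\gamma>0$, on which the constants below may depend. Let $\mathcal B$ be the union of the bounded open intervals $I\subset(0,+\infty)$ with $\mu(I)>\gamma^2|I|$. Taking subcovers of multiplicity two, we find $\mu(I)\ge\gamma^2|I|/2$ for every component $I$ of $\mathcal B$. By \eqref{eq:mu}, a component that meets $(0,R)$ is contained in $(0,2R)$, and $|\mathcal B\cap(0,R)|=o(R)$. The set $\mathcal B$ is bounded, because $\mu$ has density $\sqrt{1+\beta^2}-1<\gamma^2$ at large radii. Outside $\mathcal B$, the measure $\mu$ has no atoms and almost every radius is regular.

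Choose a regular $r_0\in(1,2)\setminus\mathcal B$, and let $\mathcal G$ be the closure of the set of regular radii in $[r_0,+\infty)\setminus\mathcal B$. By \eqref{eq:two}, $p$ extends to a $(1+\gamma^2)$-Lipschitz map on $\mathcal G$, with $|p(r)|=r$. We call the components $I=(r_1,r_2)$ of $[r_0,+\infty)\setminus\mathcal G$ \emph{gaps}. Up to a null set, each gap is a union of components of $\mathcal B$. Thus
\begin{equation}\label{eq:gap}
 r_2\le2r_1,\qquad \mu(I)\ge\gamma^2|I|/2,\qquad |p(r_2)-p(r_1)|\le|I|+\mu(I).
\end{equation}
Over each gap we join $p(r_1)$ to $p(r_2)$ by a segment. This segment makes an angle $O(\gamma)$ with the radial direction. We obtain a curve $t\mapsto e^{(1+i\beta)t+i\psi(t)}$, defined for $e^t\ge r_0$, with $|\psi'|=O(\gamma)$. We choose $\gamma$ so that $|\psi'|\le\gamma_0/2$.

We claim that $\psi=o(1)$ uniformly, for a suitable determination of the angle. Except for a set of measure $o(R)$, each $r\in(R,2R)$ is regular, lies outside $\mathcal B$, and has two further properties. First, $\int_{\partial B_r}|\nabla u-\nabla U|=o(\sqrt R)$. Second, $|u-a-U|=o(\sqrt R)$ on $\partial B_r$ outside a set of length $o(R)$. If $p(r)\notin K$, then $p(r)$ and $K$ divide $\partial B_r$ into two arcs. On each of them $u-U$ has oscillation $o(\sqrt R)$, whereas it jumps by at least $k\sqrt r$ at $K$. So one of the arcs has length $o(R)$. As $\psi$ is Lipschitz, the claim follows.

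In particular, $\psi(t)=0$ for large $t$. We extend $\psi$ linearly to zero on $[\log r_0-1,\log r_0]$. Then Lemma~\ref{lem:second} applies to $\psi$. Set
\[
 z:=u-U_\psi,\qquad D:=\int|\nabla z|^2\dd x,\qquad L:=\H^1(J_u\setminus K_\psi).
\]
Both $D$ and $L$ are finite.
\end{step}

\begin{step}[Comparison of lengths]
Over $\mathcal G$, the curve $K_\psi$ is contained in $J_u$ up to a null set. For a gap $I$, put $e_I:=\H^1(K_\psi\cap A_I)-|I|$. Then $e_I\le\mu(I)$ by \eqref{eq:gap}, and also $e_I\le\int_I(\beta^2+\psi'^2)\dd r$. Using \eqref{eq:gap} again, for small $\beta$ we get
\[
 m(A_I)-\H^1(K_\psi\cap A_I)=\mu(I)-e_I\ge\frac{\mu(I)-e_I}{80}\ge c\,m(A_I)-\frac1{80}\int_I\psi'^2\dd r
\]
with $c\in(0,1)$. We sum over the gaps and add the contribution of $\mathcal G$. The contribution of $B_{r_0}$ is bounded, so
\begin{equation}\label{eq:length}
 L-\H^1(K_\psi\setminus J_u)\ge cL-\frac1{80}N(\psi)-\int g\dd x-C .
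\end{equation}

The same facts, together with \eqref{eq:mu}, give
\[
 \H^1\big((J_u\setminus K_\psi)\cap A_{(r_0,R)}\big)+\int_{r_0}^R\psi'^2\dd r\le C\mu((0,2R))+C\beta^2R=o(R).
\]
Moreover, $\int_{A_{(r_0,R)}}|\nabla U_\psi-\nabla U|^2\le C\int_{r_0}^R(|\psi|+\psi'^2)\dd r=o(R)$. For integers $j\ge1$, let $D_j$ and $L_j$ be the parts of $D$ and $L$ that come from the annulus $\{j<t<j+2\}$. We have shown that
\begin{equation}\label{eq:small}
 D_j+L_j=o(e^j).
\end{equation}
\end{step}

\begin{step}[Sobolev approximation]
Parametrise $\R^2\setminus K_\psi$ by $(t,\theta)\mapsto\Phi_\psi(e^{(1+i\beta)t+i\theta})$. On $\Pi_j:=(j,j+2)\times(0,2\pi)$, this map multiplies lengths by a factor comparable to $e^j$. By \eqref{eq:small}, Lemma~\ref{lem:sob} applies to $z$ in $\Pi_j$. It gives $z_j\in H^1(\Pi_j)$ such that, in these coordinates,
\[
 |\{z_j\ne z\}|\le Ce^{-2j}L_j^2=o(1),\qquad\int_{\Pi_j}|\nabla z_j|^2\le CD_j .
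\]
The function $z_j-z_{j+1}$ vanishes on half of $\Pi_j\cap\Pi_{j+1}$. By Poincar\'e's inequality, its squared $L^2$ norm is at most $C(D_j+D_{j+1})$. We glue the functions $z_j$ with a partition of unity in $t$. We extend the result to $\{t<1\}$ by reflection, followed by a cut-off to its mean value. This gives $\tilde z\in H^1(\R^2\setminus K_\psi)$, with bounded support, such that
\begin{equation}\label{eq:tilde}
 \int|\nabla\tilde z|^2\le CD,\qquad\int_{\{t<1\}}|\nabla\tilde z|^2\le C,\qquad \int_{\{t>1,\ \tilde z\ne z\}}\frac{\mathrm dx}r\le C\sum_je^{-j}L_j^2=o(1)L .
\end{equation}
By \eqref{eq:free}, $\int\sigma_\psi:\nabla z=\int\sigma_\psi:(\nabla z-\nabla\tilde z)$. The last integrand vanishes almost everywhere on $\{z=\tilde z\}$. Hence the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:work}
 \Big|\int\sigma_\psi:\nabla z\dd x\Big|\le C+o(1)(D+L).
\end{equation}

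We now improve the bound on $g$. Since $\psi=o(1)$, we have $|z-a|\ge2c_0\sqrt r$ on $E$. By the assumption on $d(u-a,\cdot)$, the function $(|z_j-a|-c_0e^{j/2})_+$ vanishes on half of $\Pi_j$. By the Sobolev--Poincar\'e inequality, the integral of its fourth power is at most $CD_j^2$. Therefore the part of $\Pi_j$ corresponding to $E$ has measure at most $Ce^{-2j}(D_j^2+L_j^2)$. By \eqref{eq:small},
\[
 \int_{E\cap\{t>1\}}\frac{\mathrm dx}r\le C\sum_je^{-j}(D_j^2+L_j^2)=o(1)(D+L).
\]
Since $|\nabla u|\le|\nabla z|+Cr^{-1/2}$, inequality \eqref{eq:g} yields
\begin{equation}\label{eq:holes}
 \int g\dd x\le C+o(1)(D+L).
\end{equation}
\end{step}

\begin{step}[Conclusion]
By uniform convexity and Young's inequality, for small $\eps$,
\begin{align*}
 f(\nabla u)&\ge f(\nabla U_\psi)+2(\sigma_\psi+\varrho_\psi):\nabla z+(1-C\eps)|\nabla z|^2\\
 &\ge f(\nabla U_\psi)+2\sigma_\psi:\nabla z-(1+\eta)|\varrho_\psi|^2+\tfrac\eta4|\nabla z|^2 .
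\end{align*}
We integrate and use Lemma~\ref{lem:second}, \eqref{eq:length}, \eqref{eq:work}, and \eqref{eq:holes}. The result is
\[
 \E(u)\ge\tfrac1{80}N(\psi)+\tfrac\eta4D+cL-o(1)(D+L)-C .
\]
This proves \eqref{eq:main} for small $\delta_0$ and $\eps$.

In particular, $\int|\nabla\tilde z|^2\le C$, and the mean of $\tilde z$ on $\Pi_1$ is at bounded distance from $a$. Applying Poincar\'e's inequality on consecutive rectangles gives $\int_{B_R}|\tilde z-a|^2\le CR^2\log^2(2R)$. By \eqref{eq:tilde}, $|B_R\cap\{\tilde z\ne z\}|\le CR$. Chebyshev's inequality now gives \eqref{eq:main2}.\qedhere
\end{step}
\end{proof}

\subsection{Arbitrary competitors}
We write $v_n\Rightarrow v$ if $v_n\to v$ locally in measure, $\nabla v_n\to\nabla v$ in $L^2_{\rm loc}$, and $\H^1\res J_{v_n}\to\H^1\res J_v$ weakly$^*$. This convergence is not affected by translations and additive constants that tend to zero. As $\eps\to0$, we have $U\Rightarrow qU_0$.

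\begin{proof}[Proof of Theorem~\ref{thm:A}]\setcounter{step}{0}
Suppose that $U$ is not a global minimiser for a sequence $\eps_n\to0$. We leave implicit the dependence of $U$, $\E$, $S_R$, and $d$ on $n$, and we pass to subsequences without relabelling. By scaling, the infimum of $\E$ over the competitors equal to $U$ outside $B_1$ is a negative number $-\alpha_n$. Choose a locally bounded such competitor $u_n$ with $\E(u_n)\le-(1-\frac1n)\alpha_n$.

Fix a small absolute constant $\delta\le\delta_0/2$. Let $\mathcal S_n$ be the set of $\rho>0$ for which there are $x_0,a\in\R^2$ such that
\begin{equation}\label{eq:S}
 d(u_n(x_0+\cdot)-a,R)\le\delta\qquad\text{for all }R\ge\rho .
\end{equation}
For large $n$, the set $\mathcal S_n$ contains all large $\rho$, with $x_0=a=0$.

\begin{step}[Moving the centre]
Assume \eqref{eq:S}. Take $\zeta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. For large $\Lambda$, let $\Psi_\Lambda(x):=x+\zeta(x/\Lambda)x_0$. Then $u_n\circ\Psi_\Lambda$ is a competitor that coincides with $u_n(x_0+\cdot)$ in $B_\Lambda$, and
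\[
 \E(u_n\circ\Psi_\Lambda)=\E(u_n)+\E(U\circ\Psi_\Lambda)=\E(u_n)+O(1/\Lambda).
\]
Indeed, the first variation at $U$ vanishes, and $\nabla\Psi_\Lambda-\mathrm{Id}$ is $O(1/\Lambda)$ and supported in a region of energy $O(\Lambda)$. For large $\Lambda$ we also have $d(u_n\circ\Psi_\Lambda-a,R)\le\delta_0$ for all $R\ge\rho$. Thus Proposition~\ref{prop:main} applies to $S_\rho(u_n\circ\Psi_\Lambda)$, for all large $\Lambda$. In particular, $\alpha_n\le C\rho$ for every $\rho\in\mathcal S_n$.
\end{step}

\begin{step}[The last good scale]
By Step~1, $\inf\mathcal S_n>0$. Choose $r_n\in\mathcal S_n$ such that $r_n/2\notin\mathcal S_n$, and let $x_n,a_n$ be the corresponding vectors. Set
\[
 v_n:=S_{r_n}\big(u_n(x_n+\cdot)-a_n\big)=q\,(w_n+iw_n'),
\]
where $w_n$ and $w_n'$ are real-valued. Then $d(v_n,R)\le\delta$ for $R\ge1$. We record three facts.

First,
\begin{equation}\label{eq:centre}
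 |x_n|\le\tfrac12\max\{1,r_n\}.
\end{equation}
Otherwise, $R:=4\max\{1,r_n,|x_n|\}$ satisfies $R/8\le|x_n|\le R/4$. On $A_{(R/2,R)}$ we then have $u_n(x_n+\cdot)=U(x_n+\cdot)$. Since $|\nabla U|=(\frac k2+O(\eps_n))r^{-1/2}$, this contradicts \eqref{eq:S} if $\delta$ is small.

Second, apply Step~1 with $\Lambda$ arbitrarily large. The component of $\nabla U_\psi$ along $iq$ tends to zero in $L^2_{\rm loc}$ as $\eps_n\to0$, uniformly in $\psi$. So \eqref{eq:main} gives
\begin{equation}\label{eq:transv}
 \limsup_{n\to\infty}\int_{B_R}|\nabla w_n'|^2\le C\qquad\text{for every }R,
\end{equation}
with $C$ independent of $R$. Moreover, $J_{v_n}\cap\partial B_\rho$ contains at most one point, for all $\rho$ outside a set of measure at most $C$.

Third,
\begin{equation}\label{eq:down}
 S_{R_n}v_n\Rightarrow qU_0\qquad\text{whenever }R_n\to+\infty .
\end{equation}
Indeed, after this rescaling the quantities in \eqref{eq:main} are $O(1/R_n)$. As $|\psi(t)|^2\le e^{-t}N(\psi)$, the rescaled maps $U_\psi$ converge to $qU_0$ in the above sense. The remainder tends to zero by \eqref{eq:main} and \eqref{eq:main2}. The lower bound for the length follows from Ambrosio's theorem, applied to truncations.

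Consequently, for each large $R$ we can choose $\rho_n\in(R,2R)$ such that the restriction of $v_n$ to $\partial B_{\rho_n}$ has at most one jump and
\begin{equation}\label{eq:circle}
 \sup_{\partial B_{\rho_n}}|v_n|\le C\sqrt R,\qquad \Big(\operatorname*{osc}_{\partial B_{\rho_n}}w_n'\Big)^2\le C\int_{A_{(R,2R)}}|\nabla w_n'|^2 .
\end{equation}
\end{step}

\begin{step}[Reduction to a scalar problem]
We claim that, for every $M>0$ and all scalar functions $\hat w_n$ with $\{\hat w_n\ne w_n\}\Subset B_M$,
\begin{equation}\label{eq:scalar}
 \MS(v_n,B_M)\le\MS(\hat w_n,B_M)+o(1)\qquad\text{as }n\to\infty .
\end{equation}
We may assume that the right-hand side is bounded. Then $F$ and $\MS$ differ by $o(1)$ on all the maps below.

Suppose first that $r_n\ge c>0$. By \eqref{eq:centre}, outside a fixed disc $B_R\supset B_M$ we have $v_n=U(\cdot+x_n')+\mathrm{const}$, where $x_n'\to x'$. Therefore
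\[
 \MS(v_n,B_{2R})\le\MS(U_0(\cdot+x'),B_{2R})+o(1)\le\MS(\hat w_n,B_{2R})+o(1).
\]
The first inequality holds because $\E(u_n)\le0$. For the second, subtract the constant, truncate $\hat w_n$, and use Ambrosio's theorem and Theorem~\ref{thm:BD}(a). Outside $B_M$, the energy of $\hat w_n=w_n$ is at most that of $v_n$, and \eqref{eq:scalar} follows.

Suppose now that $r_n\to0$. By \eqref{eq:centre}, $v_n$ minimises $F$ in $B_{1/(2r_n)}$ up to an error $\alpha_n/(nr_n)\le C/n$. By \eqref{eq:transv}, we may assume that the measures $|\nabla w_n'|^2\dd x$ converge weakly$^*$ to a finite measure. Given $\kappa>0$, we can thus choose a large $R>2M$ such that $\int_{A_{(R/2,2R)}}|\nabla w_n'|^2\le\kappa$ for large $n$. By \eqref{eq:circle}, $|w_n'-c_n|\le C\sqrt\kappa$ on $\partial B_{\rho_n}$ for some constant $c_n$. Define
\[
 \hat w_n':=c_n+\zeta\max\big\{-C\sqrt\kappa,\min\{w_n'-c_n,C\sqrt\kappa\}\big\}\ \text{ in }B_{\rho_n},\qquad \hat w_n':=w_n'\ \text{ elsewhere.}
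\]
Here $\zeta=0$ in $B_{R/2}$, $\zeta=1$ outside $B_R$, and $|\nabla\zeta|\le C/R$. This function has no new jumps, is constant in $B_M$, and has Dirichlet integral at most $C\kappa$ in $B_{\rho_n}$. Comparing $v_n$ with $q(\hat w_n+i\hat w_n')$ gives \eqref{eq:scalar} with an additional error $C\kappa$. Since $\kappa$ is arbitrary, the claim is proved.
\end{step}

\begin{step}[Identification of the limit]
Let $w_n^H$ be the truncation of $w_n$ at levels $\pm H$. We may assume that $\MS(v_n,\cdot)\to\m$ weakly$^*$, and that $w_n^H\to w^H$ in $L^2_{\rm loc}$ for every integer $H$. By Ambrosio's theorem, $\MS(w^H,\cdot)\le\m$.

Fix a large $R$ and take $H$ larger than the bound $C\sqrt R$ in \eqref{eq:circle}. Let $s<s'<R$, and let $\hat w$ be bounded, with $\{\hat w\ne w^H\}\Subset B_s$. Take $\zeta\in C_c^\infty(B_{s'},[0,1])$ equal to $1$ on $B_s$. In \eqref{eq:scalar}, choose $M=3R$ and
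\[
 \hat w_n:=\zeta\hat w+(1-\zeta)w_n^H\ \text{ in }B_{\rho_n},\qquad \hat w_n:=w_n\ \text{ elsewhere.}
\]
In the limit we obtain
\[
 \m(B_s)\le\MS(\hat w,B_s)+C\,\m(\overline{B_{s'}}\setminus B_s).
\]
For almost every $s$, the last term vanishes as $s'\downarrow s$. Hence $\MS(w^H,\cdot)=\m$ in $B_R$, and $w^H$ is a local minimiser there.

By \eqref{eq:down} and a diagonal argument, $R^{-1}\m(R\,\cdot)\to\MS(U_0,\cdot)$ as $R\to+\infty$. Theorem~\ref{thm:BD}(b) then gives $w^H=\pm U_0(\cdot-y)+\mathrm{const}$ in $B_R$, for large $R$. The sign is positive because $d(v_n,R)\le\delta$. Since $\nabla w^H\ne0$ almost everywhere in $B_R$, we have $|w^H|<H$ almost everywhere there. So $w_n$ itself converges locally in measure.

The energies converge and each of their terms is lower semicontinuous. Therefore $\nabla w_n\to\nabla U_0(\cdot-y)$ and $\nabla w_n'\to0$ in $L^2_{\rm loc}$, and $\H^1\res J_{v_n}\to\H^1\res(y+K_0)$. The truncations of $w_n'$ at $\pm2$ converge to a function with zero gradient and no jump outside $y+K_0$, that is, to a constant. This constant lies in $[-1,1]$, because $d(v_n,1)\le\delta$. We conclude that, for some $a\in\R^2$,
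\begin{equation}\label{eq:lim}
 v_n(y+\cdot)-a\Rightarrow qU_0 .
\end{equation}
\end{step}

\begin{step}[Conclusion]
For every sequence $R_n\ge1/2$ we have $d(v_n(y+\cdot)-a,R_n)\to0$. This follows from \eqref{eq:lim} along bounded subsequences, and from \eqref{eq:down} along divergent ones. Hence $r_n/2\in\mathcal S_n$ for large $n$, which contradicts the choice of $r_n$.\qedhere
\end{step}
\end{proof}

\begin{remark}\label{rk:variants}
The lack of smoothness of $f_\eps$ at $\xi=0$ plays no r\^ole. Let $\tilde f$ be a regularised maximum of $f_\eps$ and $\frac12|\xi|^2+\frac14$. It is smooth and uniformly convex, and $\tilde f\ge f_\eps$, with equality for $|\xi|\ge1$. So $U$ is a local minimiser for $\tilde f$ in any disc $B_\rho$ where $|\nabla U|\ge1$. It remains one if we add the fidelity term $\int|u-U|^2$. Finally, by slicing, $U(x_1,x_2)$ is a global minimiser in $\R^N$, $N\ge3$, for the density $f_\eps(\xi_1|\xi_2)+|\xi_3|^2+\dots+|\xi_N|^2$.
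\end{remark}

\section{Non-existence of regular tips}\label{sec:notip}

We now turn to Theorem~\ref{thm:B}. It is a consequence of the following Liouville-type statement.

\begin{prop}\label{prop:liouville}
If $\eps>0$ is small enough and $\|f-f_\eps\|\le\eps^2$, then no global minimiser of $F$ has a half-line as its jump set.
\end{prop}

\begin{proof}\setcounter{step}{0}
The assumption on $f$ is invariant under simultaneous rotations of the domain and the target. So suppose that $u$ is a global minimiser with $J_u=K_0$, up to a null set. Write $f=|\xi|^2+\eps\tilde h$, where $\|\tilde h-h\|\le\eps$, and let $\tilde\omega$ be associated with $\tilde h$ as in \eqref{eq:T}. We use the coordinates $x=e^{t+i\theta}$. In this proof $o(1)\to0$ as $\eps\to0$, uniformly in $f$, $u$, and the scale.

\begin{step}[The map is close to a cracktip at every scale]
Replacing $u$ by a constant in $B_R$ shows that $F(u,B_R)\le2\pi R$. By outer variations, $\int\sigma:\nabla\zeta=0$ for all $\zeta\in H^1(\R^2\setminus K_0)$ with bounded support. Hence $u$ has a conjugate $v\in H^1_{\rm loc}(\R^2)$ that vanishes on $K_0$. Set
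\[
 a(t):=\frac{e^{-t/2}}{2\pi k}\int_0^{2\pi}\big(u\cos\tfrac\theta2+v\sin\tfrac\theta2\big)\dd\theta\in\C .
\]
We claim that, for every $n\in\Z$,
\begin{equation}\label{eq:close}
 |a(n)|=1+o(1),\qquad\int_n^{n+1}\!\!\int_0^{2\pi}\Big|e^{t/2}\nabla u-\tfrac k2\,a(n)\otimes e^{i\theta/2}\Big|^2\dd\theta\dd t=o(1).
\end{equation}
By scaling, we may take $n=0$. Consider a sequence of such minimisers $u_j$ with $\eps_j\to0$. Up to constants and subsequences, $u_j$ converges weakly to some $u_\infty$ in $H^1(B_R\setminus K_0)$, for all $R$. The convergence is strong, as we see by testing the equation with a cut-off of $u_j-u_\infty$.

The function $x\mapsto u_\infty(x^2)$ is harmonic in the upper half-plane with Neumann condition, and its Dirichlet integral grows at most quadratically. By reflection and Liouville's theorem, $u_\infty=qU_0+\mathrm{const}$ for some $q\in\C$. The vanishing of \eqref{eq:inner} passes to the limit. With $X=(\zeta(r),0)$ and \eqref{eq:flux}, it gives $|q|=1$. Since the conjugates converge to $qV_0$, we have $a(0)\to q$, and \eqref{eq:close} follows.
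\end{step}

\begin{step}[Drift of the opening]
The conjugacy relations read
\[
 \partial_tu=\partial_\theta v-\tfrac\eps2e^tD\tilde h(\nabla u)e^{i\theta},\qquad \partial_tv=-\partial_\theta u-\tfrac\eps2e^tD\tilde h(\nabla u)\,ie^{i\theta}.
\]
Integrating by parts in $\theta$, we find
\[
 a'(t)=-\frac{\eps}{4\pi k}\int_0^{2\pi}D\tilde h(e^{t/2}\nabla u)\,e^{3i\theta/2}\dd\theta .
\]
By \eqref{eq:close} and Lemma~\ref{lem:int}, we can choose arguments $\chi_n$ of $a(n)$ such that
\[
 \chi_{n+1}-\chi_n=\tfrac\eps2\big(\cos2\chi_n+o(1)\big).
\]
All steps have size at most $\eps$. On each interval where $|\cos2\chi|\ge1/4$, they have size at least $\eps/10$ and the sign of $\cos2\chi$. Consequently, $\chi_n$ eventually stays in a single component of $\{|\cos2\chi|<1/2\}$. Thus there is $n_0$ such that, for $n\ge n_0$, the numbers $\sin2\chi_n$ have the same sign and absolute value at least $1/2$.
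\end{step}

\begin{step}[Balance of forces]
Let $n_1>n_0$, and let $\zeta(t)$ be a $1$-Lipschitz function equal to $1$ on $[n_0,n_1]$ and to $0$ outside $[n_0-1,n_1+1]$. Set
\[
 X:=-\Big(\theta\,\zeta(t),\ \int_t^{+\infty}\zeta\Big).
\]
The field $(X_1,0)$ is discontinuous across $K_0$, but it is tangent to $K_0$ and vanishes near the origin. So it generates bi-Lipschitz deformations of the slit plane onto itself. The field $(0,X_2)$ is Lipschitz and changes the length of $K_0$ only at second order. By minimality, $\int T:\nabla X\dd x=0$. On the other hand, \eqref{eq:T} gives
\[
 T:\nabla X=-\eps\,\zeta\,\tilde\omega(\nabla u)\,\frac{\cos\theta}r+O\Big(\frac{|\zeta'|\,|\nabla u|^2}r\Big).
\]
The integral of the last term is bounded independently of $n_1$. By \eqref{eq:close} and Lemma~\ref{lem:int},
\[
 \eps\,\Big|\sum_{n=n_0}^{n_1-1}\big(\tfrac12\sin2\chi_n+o(1)\big)\Big|\le C .
\]
As $n_1\to+\infty$, this contradicts Step~2.\qedhere
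\end{step}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]\setcounter{step}{0}
We prove (i) by blow-up. For (ii), we show that a $C^1$ network would have to contain a regular tip.

\begin{step}[Proof of (i)]
Suppose that $u$ has a regular tip. We may assume that, near the origin, $J_u$ is the graph of a $C^1$ function $\varphi$ over $\{x_1\ge0\}$, with $\varphi(0)=\varphi'(0)=0$. Extend $\varphi$ by zero, and set $\Psi(x):=(x_1,x_2+\varphi(x_1))$ and $u_\rho(x):=\rho^{-1/2}u(\Psi(\rho x))$.

We have $F(u,B_\rho)\le2\pi\rho$. So, up to constants and along a sequence $\rho\to0$, the maps $u_\rho$ converge weakly to some $u_0$ in $H^1(B_R\setminus K_0)$, for all $R$. We may assume that their energy measures converge weakly$^*$. Since $\nabla\Psi(0)=\mathrm{Id}$,
\[
 F(u_\rho,B_R)\le(1+o(1))F(\hat u,B_R)\qquad\text{whenever }\{\hat u\ne u_\rho\}\Subset B_R .
\]
Given $w$ with $\{w\ne u_0\}\Subset B_s$, take $\hat u=\zeta w+(1-\zeta)u_\rho$, where $\zeta\in C_c^\infty(B_{s'},[0,1])$ equals $1$ on $B_s$. Let $\rho\to0$ and then $s'\downarrow s$. By convexity of $f$, for almost every $s$ we obtain
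\[
 \int_{B_s}f(\nabla u_0)\dd x+\H^1(K_0\cap B_s)\le F(w,B_s).
\]
Thus $u_0$ is a global minimiser. Taking $w=u_0$ shows that $J_{u_0}=K_0$ up to a null set. This contradicts Proposition~\ref{prop:liouville}.
\end{step}

\begin{step}[A circle that meets the crack once]
Let $u$ be as in (ii), and put $n(r):=\#(J_u\cap\partial B_r)$. We claim that, if $\eps_0$ is small, then $n=1$ on a subset of $(0,1)$ of positive measure.

Consider a sequence of such minimisers $u_j$ for which $\eps_0\to0$. Then $\MS(u_j,B_2)\le\MS(U_0,B_2)+o(1)$. Let $w_j$ be the first component of $u_j$, truncated at $\pm2$. A subsequence converges to a function $w$ that equals $U_0$ outside $B_1$ and has no more energy than $U_0$. By Theorem~\ref{thm:BD}(a), $w$ extends to a global minimiser, and by Theorem~\ref{thm:BD}(b), $w=U_0$. Lower semicontinuity now gives $\H^1(J_{u_j}\cap B_2)\to2$, so $\int_0^2n_j\dd r\le2+o(1)$.

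On a circle without jumps and with bounded Dirichlet integral, $w_j$ is uniformly H\"older continuous, and so it cannot approach $U_0$ in $L^1$. Hence $|\{n_j=0\}|\to0$. It follows that $n_j\to1$ in measure, which proves the claim.
\end{step}

\begin{step}[Proof of (ii)]
Suppose that $J_u$ is a $C^1$ network $\Gamma$ in $B_1$. By Step~2 and Sard's theorem, some circle $\partial B_r$ with $r<1$ meets $\Gamma$ transversally in exactly one point, which is not a vertex. Then $\Gamma\cap\overline{B_r}$ is a finite graph. By (i), it has no vertex of degree one in $B_r$. It therefore contains a cycle, which bounds a Jordan domain $G\Subset B_1$.

We exclude this by the usual argument; compare \cite[Lemma~4.3.1]{DLF} and \cite{DDF}. Choose $x\in\partial G$, not a vertex, such that $\int_{B_\rho(x)}|\nabla u|^2=o(\rho)$ as $\rho\to0$. This holds at $\H^1$-almost every point. For small $\rho$, reflect $u$ from the exterior of $G$ across $\partial G$. We obtain $\hat u\in H^1(B_\rho(x))$ with Dirichlet integral $o(\rho)$. Let $c$ be its mean, and let $\zeta\in C_c^\infty(B_\rho(x))$ equal $1$ on $B_{\rho/2}(x)$, with $|\nabla\zeta|\le C/\rho$. Replace $u$ in $G$ by $c+\zeta(\hat u-c)$. This removes a part of the jump set of length at least $\rho$, and adds at most $o(\rho)$ to the bulk energy. Hence $u$ is not a minimiser, a contradiction.\qedhere
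\end{step}
\end{proof}

\begin{remark}\label{rk:torus}
Part (i) also holds for maps with values in the flat torus $\R^2/\Z^2$. Near a regular tip, such a map is of class $H^1$ in a simply connected slit disc, so it lifts to $\R^2$. Projecting a competitor to the torus does not increase its energy. The lifting of a local minimiser is therefore a local minimiser with a regular tip.
\end{remark}

\end{document}
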